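# On Kudla's Green forms for signature (2g,2g)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kudla's conjectures predict that generating series of arithmetic special cycles are modular. Berndt and Kühn treated the Hecke correspondences on a product of two modular curves. We replace the second curve by a family of principally polarized abelian varieties of any dimension $g$. For $g>1$ the orthogonal symmetric space is then no longer hermitian. We prove, over the integers and in every genus, that the arithmetic generating series is a Siegel modular form of weight $2g$. It extends across the cusp after an explicit boundary correction. For Jacobians, in genus one and with $6$ inverted, it suffices to modify the Green currents near the cusp.

## Introduction

Kudla [Ku] conjectured that special cycles with suitable Green currents are the Fourier coefficients of modular forms with values in arithmetic Chow groups. Berndt and Kühn [BK] studied the Hecke correspondences on $X(1)\times X(1)$. They cut off Kudla's Green function near the boundary and obtained a form of weight $2$. Arithmetic modularity is also known for Shimura curves [KRY] and for divisors on orthogonal and unitary Shimura varieties [HM], [BHKRY], [ES]. Chen and Zhu [CZ] treat arithmetic degrees on the product of modular curves.

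A Hecke correspondence parametrizes homomorphisms between two elliptic curves. Here we consider homomorphisms from an elliptic curve to an abelian variety of dimension $g$. They belong to a lattice of signature $(2g,2g)$, and their cycles have codimension $g$. Modularity in cohomology is due to Greer and Lian [GL], García, Greer and Iribar López [GGI], and Yao [Y]. We know of no earlier result in arithmetic Chow groups for $g>1$.

Let $A/S$ be a principally polarized abelian scheme as in 1.1. Put $X=X(1)\times S$, let $\pi:X\to S$ be the projection, and set $D=\infty\times S$ and $Y=X\setminus D$. The $r$-tuples of homomorphisms with Gram matrix $T$ define classes $\widehat Z(T,v)\in\widehat{CH}^{rg}(Y)$. For $T\ne0$ they are given by pairs $(Z(T),\Xi(T,v))$. Here $v=\operatorname{Im}\tau$ for $\tau$ in the Siegel half space of genus $r$, and $q^T=e^{2\pi i\operatorname{tr}(T\tau)}$.

Let $\rho$ be a cut-off function supported in an arbitrarily small neighbourhood of the cusp. It determines modified classes $\widehat Z_\rho(T,v)$ on $X$ and an arithmetic lift $\widehat D$ of $D$. For $T\neq0$ we write $\widehat N(T,v)=(\pi_*Z(T),\pi_*\Xi(T,v))$. The zero-terms are defined in 3.1 and 4.4.

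**Main Theorem.** *Let $g,r\ge1$.*

*(i) The series $\sum_T\widehat Z(T,v)\,q^T$ is a modular form of weight $2g$ for $\mathrm{Sp}_{2r}(\mathbb Z)$ with values in $\widehat{CH}^{rg}(Y)$.*

*(ii) For every $\rho$, the series*
$$\sum_T\big(\widehat Z_\rho(T,v)-\widehat D\cdot\pi^*\widehat N(T,v)\big)\,q^T$$
*is such a form with values in $\widehat{CH}^{rg}(X)$. The curvature forms of the $\widehat N(T,v)$ also form a modular series.*

*(iii) Let $r=1$, let $A$ be the Jacobian of a smooth curve, and let $6$ be invertible on $S$. For $m\ne0$ there are Green currents for $Z(m)$ on $X$, equal to $\Xi(m,v)$ outside the support of $\rho$, with the following property. Together with a suitable zero-term, their classes form a modular form of weight $2g$ with values in $\widehat{CH}^g(X)$.*

For $g=r=1$ we recover the theorem of [BK] on all of $X(1)\times X(1)$, with two corrections to its Green functions (5.2 and 5.3).

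The cycles $Z(T)$ are rationally trivial on $Y$, so the content of (i) is arithmetic. For example, (i) gives a modular series of arithmetic degrees on every regular projective arithmetic variety of dimension $rg$ that maps to $Y$.

For $r=1$ one would like the series $\sum\widehat Z_\rho(m,v)q^m$ to be modular for every $A$, with no further change. We do not prove this. By (ii) it amounts to the modularity of the $\widehat N(m,v)$, which contains the conjecture of Greer and Lian in the Chow group of $\mathcal A_g$. The additional change of the Green currents in (iii) depends on choices.

**Discussion of the results and guide to the paper**

Section 1 introduces the cycles. Section 2 defines their Green forms and shows that they decay exponentially at the cusp for $T\neq0$. The zero-term is more delicate and occupies section 3. Write $b=rg$ and $L=\operatorname{Lie}(A^r)$.

**Theorem A.** *The class $\widehat Z(0,v)$ is represented by a smooth form. Near $D$ this form equals $\log|j|^2\,\psi_0$ up to an exponentially small term, where $\psi_0=-\frac1{12}c_{b-1}(\bar L)$ if $b>1$, and $\psi_0=-\frac1{12}+\frac1{4\pi v}$ if $b=1$.*

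Berndt and Kühn determine an arithmetic class from its curvature and its value at the cusp. Section 4 turns this idea into a formula. Let $\varphi(T,v)$ be the Fourier coefficients of the Kudla–Millson theta series.

**Theorem B.** *For all $T$,*
$$\widehat Z(T,v)=a\big(G(T,v)\big),\qquad G(T,v)=\int_{z'\in X(1)}\log|j(z)-j(z')|^2\;\varphi(T,v)(z',\cdot).$$

The Main Theorem is proved in section 5. Part (iii) needs a geometric input over $\mathbb Z[1/6]$, which we prove in the appendix.

**Theorem C.** *Let $g\ge2$. The cycles $N(m)=\pi_*Z(m)$, $m\ge1$, of the universal Jacobian are the non-constant coefficients of an element of $M_{2g}(\mathrm{SL}_2(\mathbb Z))\otimes CH^{g-1}(\mathcal M_{g,\mathbb Z[1/6]})_{\mathbb Q}$.*

## 1. Products with the modular curve and their special cycles

**1.1. Notation.** Let $S$ be a smooth quasi-projective scheme over $\mathbb Z$, and $A/S$ a principally polarized abelian scheme of relative dimension $g$. We assume one of the following.

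- The classifying map $S\to\mathcal A_g$ is smooth.
- We have $r=1$ and $g\ge2$, and $A$ is the Jacobian of a curve whose classifying map $S\to\mathcal M_g$ is smooth.

We regard $X(1)$ as the stack $\overline{\mathcal M}_{1,1}$, so forms and currents are taken in the orbifold sense. We use the arithmetic Chow groups of [GS], [Gi] with rational coefficients, or with real coefficients if $b=1$. We put $a(\eta)=(0,\eta)$ and $dd^c=\frac i{2\pi}\partial\bar\partial$. The sign $\equiv$ means equality modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$.

Flat pull-back by $j$ identifies cycles on $\mathbb P^1_S$ with cycles on $X$. Thus $D$ is the polar divisor of $j$, and $\pi_*$ is integration over a fundamental domain.

**1.2. Definition.** Following [KRY] and [ES], we call $\sum\hat z(T,v)q^T$ *modular of weight $k$* if
$$\hat z(T,v)=\sum_{i}c_i(T,v)\,\hat z_i+a(\eta(T,v)).$$
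Here the sum over $i$ is finite, and each $\sum c_i(T,v)q^T$ is a scalar, possibly non-holomorphic, modular form of weight $k$. The series $\sum\eta(T,v)q^T$ must converge, in the $C^\infty$ topology, to a form-valued function that transforms with weight $k$.

**1.3. Definition.** Let $\mathcal Z(T)\to Y$ parametrize the $r$-tuples of homomorphisms $E\to A$ with Gram matrix $T$ for the quadratic form $Q(x)=x^\vee x$.

This map is finite and unramified. For $T\ne0$ the stack $\mathcal Z(T)$ is even proper over $S$. Indeed, an isogeny factor of an abelian variety with good reduction has good reduction, and homomorphisms extend to Néron models. So the image of $\mathcal Z(T)$ is closed in $X$ and disjoint from $D$.

**1.4. Complex description.** Write $E=\mathbb C/(\mathbb Z+z\mathbb Z)$ and $y=\operatorname{Im}z$. Let $\omega_0$ be $2\pi i$ times the standard differential, a generator of the Hodge bundle $\omega$. Put $B=A^r$ and let $\Lambda\subset L$ be its period lattice. Let $h_v$ be the hermitian form of the polarization of $A$, tensored with $v$.

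An $r$-tuple $x$ of homomorphisms of period lattices is given by the images $x',x''\in\Lambda$ of $1$ and $z$. For $r=1$ these pairs form an even unimodular lattice of signature $(2g,2g)$. The tuple $x$ is holomorphic exactly on the zero scheme of the section
$$s_x=\omega_0^{-1}\otimes(x''-zx')\quad\text{of}\quad\mathcal N=\omega^{-1}\otimes L .$$
We give $\mathcal N$ the metric $\|\omega_0^{-1}\otimes l\|^2=\pi h_v(l)/y$. Then
$$\|s_x\|^2+2\pi\operatorname{tr}(vQ(x))=\pi\Big(y\,h_v(x')+\frac1y\,h_v\big(x''-\operatorname{Re}(z)x'\big)\Big).\tag{1.1}$$
The bracket on the right is the majorant.

## 2. Kudla's Green forms

**Definition of the Green forms**

Let $\bar{\mathcal F}$ be a hermitian holomorphic bundle of rank $b$, with Chern connection $\nabla$ and curvature $\Omega$. Let $w$ be the tautological section on its total space. In a unitary frame, with odd variables $\theta_i,\bar\theta_i$, put
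$$\mathsf E=\exp\big(\bar\theta\cdot\nabla w+\overline{\nabla w}\cdot\theta+\bar\theta\,\Omega\,\theta\big),$$
$$\varphi=\Big(\frac i{2\pi}\Big)^{b}e^{-\|w\|^2}\!\int\mathsf E,\qquad \nu=\Big(\frac i{2\pi}\Big)^{b-1}e^{-\|w\|^2}\!\int(\bar\theta\cdot\theta)\,\mathsf E .$$
The Berezin integral is normalized by $\int\exp(\bar\theta M\theta)=\det M$. A subscript $t$ denotes pull-back by $w\mapsto\sqrt t\,w$.

The form $\varphi$ is the Mathai–Quillen Thom form. By [BGS, §3],
$$t\,\partial_t\varphi_t=-dd^c\nu_t,\qquad dd^c\xi+\delta_0=\varphi\quad\text{for}\quad\xi=\int_1^\infty\nu_t\,\frac{dt}t .\tag{2.1}$$
For $b=1$ we get Kudla's function $\xi=-\operatorname{Ei}(-\|w\|^2)$. The use of such forms for special cycles is due to Garcia and Sankaran [GaS].

We take $\bar{\mathcal F}=\bar{\mathcal N}$ and put
$$\varphi(T,v)=\sum_{Q(x)=T}s_x^*\varphi,\qquad\Theta(\tau)=\sum_T\varphi(T,v)\,q^T .$$

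**2.1. Theorem** (Kudla–Millson [KM], Garcia [Ga]). *The series $\Theta$ is the pull-back to $Y(\mathbb C)$ of the Kudla–Millson theta series. In particular it transforms with weight $2g$ under $\mathrm{Sp}_{2r}(\mathbb Z)$.*

We shall twice use the following Gaussian integral. Suppose that $\nabla w=\Pi n$ is linear in a centred Gaussian vector $n$, and that $\Pi n\wedge{}^t(\Pi n)$ has mean zero. Then
$$\operatorname{mean}(\mathsf E)=\exp\big(\bar\theta(\Omega+M)\theta\big),\qquad M=\operatorname{mean}\big(\Pi n\wedge(\Pi n)^*\big).\tag{2.2}$$

**2.2. Definition.** Let $T\ne0$. A pair $(Z(T),\Xi(T,v))$ is *admissible* if

- $Z(T)$ is a cycle of codimension $b$ supported on the image of $\mathcal Z(T)$;
- $\Xi(T,v)$ is a current which equals $\sum_{Q(x)=T}s_x^*\xi$ off this image;
- $dd^c\Xi(T,v)+\delta_{Z(T)}=\varphi(T,v)$.

Its class is denoted by $\widehat Z(T,v)$.

Theorem B and parts (i) and (ii) of the Main Theorem hold for every admissible pair. So they do not depend on how one defines virtual cycles in positive characteristic.

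**2.3. Proposition.** *Admissible pairs exist. For $r=1$ one may take the Zariski closure of the image cycle of $\mathcal Z(m)_{\mathbb Q}$, together with $\sum_{Q(x)=m} s_x^*\xi$.*

For $r=1$ we always make this choice.

**Proof.** Suppose first that $S\to\mathcal A_g$ is smooth. Near a zero of $s_x$, describe the complex structures of $E$ and $A$ by Beltrami tensors $\mu_E,\mu_A$. The equations $s_x=0$ become $\mu_A\bar x_i=x_i\mu_E$. These are linear, so the zero scheme is smooth.

For $r=1$ the section is transversal. This also holds for Jacobians, where the dual of its derivative is multiplication by a non-zero differential, $H^0(K_C)\to H^0(K_C^2)$. So (2.1) settles the case $r=1$.

In general, $ds_x$ is given by the Kodaira–Spencer map. It embeds the normal bundle of $i:\mathcal Z(T)_{\mathbb Q}\to Y_{\mathbb Q}$ in $\mathcal N$. Let $\bar{\mathcal E}$ be the quotient. Rescaling the normal coordinates by $t^{-1/2}$ gives, as currents,
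$$s_x^*\varphi_t=i_*\alpha+O(t^{-1/2}),\qquad s_x^*\nu_t=i_*\alpha'+O(t^{-1/2}).$$
Here $\alpha$ and $\alpha'$ are the integrals of $\varphi$ and $\nu$ over the fibres of the normal bundle.

In $\alpha$ the vertical differentials use up the normal variables $\theta,\bar\theta$. Apply (2.2) to the remaining variables, with $\Pi$ the second fundamental form. The Gauss equation then gives $\alpha=c_{\rm top}(\bar{\mathcal E})$.

Put $\xi(x)=\int_1^\infty(s_x^*\nu_t-i_*\alpha')\,dt/t$. By (2.1) we have $dd^c i_*\alpha'=0$ and $dd^c\xi(x)+i_*\alpha=s_x^*\varphi$. Let $(z_0,g_0)$ represent $\hat c_{\rm top}(\bar{\mathcal E})$. The closure of $i_*z_0$, together with $\sum\xi(x)+i_*g_0$, is admissible. The sums converge by (1.1). $\square$

**The Green forms at the cusp**

We call a form *small* if, for large $y$, it is smooth and all derivatives of its coefficients are $O(e^{-cy})$ for some $c>0$. Here we use $z$ and local coordinates on $S(\mathbb C)$, and the bounds are locally uniform on $S(\mathbb C)$.

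**2.4. Lemma.** *The terms with $x'\ne0$ in $\Theta$ sum absolutely to a small form, locally uniformly in $\tau$. The same holds for the terms with $x'\neq0$ in $\sum_{Q(x)=T}s_x^*\xi$. In particular $\Xi(T,v)$ is small for $T\ne0$.*

**Proof.** Every derivative of $s_x^*\varphi$ is bounded by $e^{-\|s_x\|^2}$ times a polynomial in $y$ and $|x|$. The same is true of $s_x^*\xi$ where $\|s_x\|\ge1$. For $x'\neq0$ the right side of (1.1) is at least $cy$, and the sum over $x''$ costs only a power of $y$. Finally, $x'=0$ implies $Q(x)=0$. $\square$

For the terms with $x'=0$ we use $\omega_0$ to identify $\bar{\mathcal N}$ with $(L,\pi h_v/y)$. Summing over translates by $\Lambda$ gives forms on $\mathbb H\times B(\mathbb C)$:
$$\Phi_t=\sum_{\lambda\in\Lambda}\varphi_t(w+\lambda),\qquad \Upsilon_t=\sum_{\lambda\in\Lambda}\nu_t(w+\lambda).$$
We write $u\in\Lambda_{\mathbb R}$ for flat coordinates on the fibres, and call the degree in the $du$ the *fibre degree*. Let $0_B$ be the unit section.

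**2.5. Lemma.** *The constant Fourier mode of $\Phi_t$ has fibre degree $2b$. That of $\Upsilon_t$ is $\beta/t$, where $\beta$ has fibre degree $2b-2$ and does not depend on $t$. For $b=1$ we have $\beta=y/v$. For $t\le1\le y$ the other modes sum to $O(e^{-cy/t})$, with all derivatives.*

**Proof.** The last claim is Poisson summation. The constant modes are integrals over $u\in\Lambda_{\mathbb R}$. To compute them, we change basis by $v^{1/2}$ and assume $v=1$.

Decompose $x=(0,u)$ into its complex linear part $x^+$ and its antilinear part $x^-$. Since $x$ is isotropic, $\|w\|^2=2\pi|x^-|^2=2\pi|x^+|^2$. In particular $u\mapsto x^+$ is an isomorphism.

We have $\nabla w=s_{(0,du)}+\Pi x^+$, where $\Pi$ is, up to sign, the Higgs field of the Hodge structure on $\operatorname{Hom}(H_1(E),H_1(B))$. Flatness of the Gauss–Manin connection gives
$$\Pi\wedge{}^t\Pi=0,\qquad \Omega=-\Pi\wedge\Pi^*,$$
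with the adjoint taken for the Hodge metrics. Our metric on $\mathcal N$ is $4\pi$ times the Hodge metric, and $x^+$ has variance $1/4\pi$. So $M=-\Omega$ in (2.2).

Thus only the terms in $du$ survive in the mean of $\mathsf E$. This gives the fibre degrees. A constant mode of fibre degree $k$ scales by $t^{k/2-b}$. For $b=1$ the lattice has covolume $\pi v/y$, which gives $\beta=y/v$. $\square$

**2.6. Corollary.** *The forms $\Theta(\tau)$ and $\varphi(T,v)$ are small.*

**Proof.** The terms with $x'=0$ sum to $0_B^*\Phi_1$, and the constant mode restricts to zero. $\square$

## 3. The zero-term

The vector $x=0$ contributes the self-intersection of the zero section. For a hermitian bundle $\bar{\mathcal F}$, let $\hat{\mathrm e}(\bar{\mathcal F})$ be the pull-back to the base of the class (zero section, $\xi$). It is the arithmetic top Chern class up to normalization. More precisely, by [BGS, §§3–4] there is a universal constant $c$ with
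$$\hat{\mathrm e}(\bar{\mathcal F})=\hat c_b(\bar{\mathcal F})+a\big(c\cdot c_{b-1}(\bar{\mathcal F})\big).\tag{3.1}$$

**3.1. Definition.** We put
$$\widehat Z(0,v)=\hat{\mathrm e}(\bar{\mathcal N})+a\Big(\sum_{x\ne0,\ Q(x)=0}s_x^*\xi\Big).$$
The sections in this sum vanish nowhere, since a non-zero homomorphism has positive degree.

We need the canonical Green current of Maillot and Rössler [MR, Theorem 1.1]. This is a Green current $\mathfrak g_B$ for $0_B$ with $[2]_*\mathfrak g_B\equiv\mathfrak g_B$. The class $(0_B,\mathfrak g_B)$ equals $(-1)^b$ times the degree $b$ part of the push-forward to $B$ of $\widehat{\rm ch}(\bar{\mathcal P})$. Here $\bar{\mathcal P}$ is the rigidified Poincaré bundle with its canonical metric. As it is trivial on $0_B\times B^\vee$, we have
$$0_B^*(0_B,\mathfrak g_B)=0.\tag{3.2}$$

Choose a metric $h'$ on the bundle $L$ over $Y$ which equals $\pi h_v/y$ for $y>2$. Using $h'$, put $g'=\sum_\lambda\xi(w+\lambda)$. This is a Green current for $0_B$ on $B_Y=B\times_SY$.

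**3.2. Lemma.** *Over the cusp neighbourhood $y>2$ we have $g'\equiv\mathfrak g_B+\beta+\epsilon$, where $\epsilon$ is smooth and small.*

**Proof.** Put $\mathfrak g=\int_0^\infty(\Upsilon_t-\beta/t)\,dt/t$. By 2.5 this converges, and $g'=\mathfrak g+\beta+\epsilon$ with $\epsilon$ smooth and small. From $[2]_*\Upsilon_t=\Upsilon_{t/4}$ we get $[2]_*\mathfrak g=\mathfrak g$.

By the regularity theorem [GS, 1.2.2], $\mathfrak g-\mathfrak g_B\equiv\eta$ for a smooth form $\eta$. Moreover $(1-[2]_*)\eta=\partial\eta_1+\bar\partial\eta_2$ with smooth $\eta_1,\eta_2$.

The operator $1-[2]_*$ is bijective on smooth forms of degree less than $2b$. Indeed, on constant modes of fibre degree $k$ it is the scalar $1-2^{2b-k}$. On forms without constant mode, the series $\sum_n[2]_*^n$ converges in $C^\infty$, because Fourier coefficients decay rapidly. The inverse commutes with $\partial$ and $\bar\partial$. Hence $\eta\equiv0$. $\square$

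**3.3. Lemma.** *We have $0_B^*(0_B,g')=\hat{\mathrm e}(L,h')+a\big(\sum_{\lambda\ne0}\lambda^*\xi\big)$.*

**Proof.** The terms with $\lambda\ne0$ are smooth near $0_B$. So we must compare the self-intersections formed with $\xi$ in $B_Y$ and in the total space of $L$.

Take the deformation of $B_Y$ to the normal cone of $0_B$, over $\mathbb P^1$, with the cone at $\infty$. The exponential map identifies a neighbourhood of $Y\times\mathbb P^1$ with a neighbourhood of zero in its normal bundle $L(-1)$. Give $L(-1)$ a metric which is $h'$ over $0$. Transport $\xi$, cut it off, and pull the resulting class back to $Y\times\mathbb P^1$. Now subtract $\hat{\mathrm e}(\overline{L(-1)})$.

The difference has curvature zero and vanishes over $\infty$. By [GS, 4.4.6] it also vanishes over $0$. $\square$

**Proof of Theorem A.** By (3.2), 3.2 and 3.3,
$$\hat{\mathrm e}(L,h')+a\Big(\sum_{\lambda\ne0}\lambda^*\xi\Big)=a(\eta'),$$
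where $\eta'\equiv0_B^*\beta+0_B^*\epsilon$ for $y>2$. For $b>1$ we have $0_B^*\beta=0$.

We may choose $h'$ so that $\bar{\mathcal N}=\bar\omega^{-1}\otimes(L,h')$, for a metric on $\omega$ with $\|\omega_0\|=1$ when $y>2$. On $Y$ we have $\hat c_1(\bar\omega^{-1})=a(\frac1{12}\log\|\Delta\|^2)$, and the curvature of $\bar\omega$ vanishes for $y>2$. So (3.1) gives $\hat{\mathrm e}(\bar{\mathcal N})-\hat{\mathrm e}(L,h')=a(\eta'')$, where for $y>2$
$$\eta''=\tfrac1{12}\log|\Delta|^2\,c_{b-1}(L,h')\equiv\tfrac1{12}\log|\Delta|^2\,c_{b-1}(L,h_v).$$
The last step holds because $\log|\Delta|^2$ is pluriharmonic and the two Chern forms differ by a $dd^c$-exact form.

By 2.4, the sum in 3.1 differs from $\sum_{\lambda\neq0}\lambda^*\xi$ by a small form. Also $\log|\Delta|^2+\log|j|^2$ and $4\pi y-\log|j|^2$ are small. So $\widehat Z(0,v)$ is represented by a smooth form which near $D$ is $\equiv\log|j|^2\psi_0$ plus a small form. Cutting off the primitives and subtracting their derivatives turns this congruence into an equality. $\square$

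## 4. Generating series of differential forms and boundary corrections

Let $\eta$ be a current on $Y(\mathbb C)$ which is small near $D$. It extends to $X(\mathbb C)$ by integration. With $\Gamma(z,z')=\log|j(z)-j(z')|^2$, put
$$\mathcal G\eta=\int_{z'}\Gamma(z,z')\,\eta(z',\cdot).$$
This operator lowers the bidegree by $(1,1)$, and $G(T,v)=\mathcal G\varphi(T,v)$.

**4.1. Lemma.** *On $X$ we have $\mathcal G(dd^c\eta)\equiv\eta-\delta_D\wedge\pi^*\pi_*\eta$.*

**Proof.** Locally on $X(1)^2$, the function $\Gamma-\log(1+|j(z')|^2)$ is a smooth function plus a combination of terms $\log|f|^2$. Each $f$ is the equation of the graph of a local automorphism, or of $z=\infty$. So integrating $\Gamma$ or its derivatives over $z$, against a test form on $X$, gives a smooth form in $z'$ of growth $O(y')$. Hence the products below are defined, and Stokes' formula in $z'$ has no boundary term.

Now integrate the identity
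$$\Gamma\,\partial\bar\partial\eta-\partial\bar\partial\Gamma\wedge\eta=\partial(\Gamma\,\bar\partial\eta)+\bar\partial(\partial\Gamma\wedge\eta)$$
over $z'$. The claim follows from $dd^c\Gamma=\delta_{j(z)=j(z')}-\delta_{z=\infty}$, which holds for $z'\neq\infty$. $\square$

**4.2. Lemma.** *Let $Z$ be a cycle on $X$ disjoint from $D$. Then $(Z-D\cdot\pi^*\pi_*Z,\,-\mathcal G\delta_Z)$ is zero in the arithmetic Chow group.*

**Proof.** We may assume that $Z$ is an integral subscheme of $\mathbb P^1_S$. It is finite over $S$, and $j$ restricts to a regular function $j_Z$ on it. The pair is the push-forward of $\widehat{\rm div}(j-j_Z)$ from $\mathbb P^1\times Z$. $\square$

**Proof of Theorem B.** Let $T\ne0$ and write $Z=Z(T)$, $\Xi=\Xi(T,v)$. By 2.4 we may apply 4.1 to $\Xi$. Together with 4.2 this gives the equivalence of pairs on $X$
$$(Z,\Xi)\sim\big(D\cdot\pi^*\pi_*Z,\ G(T,v)+\delta_D\wedge\pi^*\pi_*\Xi\big).\tag{4.1}$$
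Restricting to $Y$ proves the claim.

For the zero-term, let $\rho$ be a smooth function of $y$, supported in $y>2$ and equal to $1$ for large $y$. Put
$$g_D=\rho\log|j|^2,\qquad\widehat D=(D,g_D),$$
and let $\mu_D$ be the curvature of $\widehat D$. Then $\mathcal G\mu_D=g_D$, since the difference is harmonic and tends to zero at the cusp.

By Theorem A, $\widehat Z(0,v)=a(g_D\psi_0+\eta_0)$ with $\eta_0$ smooth and small. Its curvature is $\varphi(0,v)=\mu_D\wedge\psi_0+dd^c\eta_0$. So 4.1 gives $G(0,v)\equiv g_D\psi_0+\eta_0$ on $Y$. $\square$

We now put
$$\psi(T,v)=\pi_*\varphi(T,v),\qquad G_0(T,v)=G(T,v)-g_D\,\psi(T,v).$$

**4.3. Proposition.** *The generating series of $G(T,v)$, $\psi(T,v)$ and $G_0(T,v)$ converge in $C^\infty$ on $Y(\mathbb C)$ and transform with weight $2g$.*

**Proof.** By 2.4 and 2.6 we may integrate $\Theta$ term by term. The first two series are therefore $\mathcal G\Theta$ and $\pi_*\Theta$. These operators do not involve $\tau$, so 2.1 applies. $\square$

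**4.4. Definition.** For $T\ne0$ we put
$$\widehat Z_\rho(T,v)=\big(Z(T),\ \Xi(T,v)-\rho\,G_0(T,v)\big),\qquad\widehat N(T,v)=\big(\pi_*Z(T),\pi_*\Xi(T,v)\big).$$
We put $\widehat N(0,v)=-\frac1{12}\hat c_{b-1}(L,h_v)+a(\pi_*\eta_0)$ if $b>1$, and $\widehat N(0,v)=\psi_0$ if $b=1$. We define $\widehat Z_\rho(0,v)$ by formula (4.2) below. By Theorem B, it extends the class $\widehat Z(0,v)-a(\rho G_0(0,v))$ from $Y$ to $X$.

In all cases $\widehat N(T,v)\in\widehat{CH}^{b-1}(S)$ has curvature $\psi(T,v)$, because $\pi_*$ commutes with $dd^c$ on currents that are small near $D$.

**4.5. Proposition.** *For $T\ne0$ the current $\Xi(T,v)-\rho G_0(T,v)$ is a Green current for $Z(T)$ on $X$ in the sense of Gillet and Soulé, and*
$$\widehat Z_\rho(T,v)=\widehat D\cdot\pi^*\widehat N(T,v)+a\big((1-\rho)\,G_0(T,v)\big).\tag{4.2}$$

**Proof.** The product $\widehat D\cdot\pi^*\widehat N(T,v)$ has Green current $\delta_D\wedge\pi^*\pi_*\Xi+g_D\psi(T,v)$. So (4.2) follows from (4.1). The form $(1-\rho)G_0(T,v)$ is smooth on $X$. Hence the right side of (4.2) has smooth curvature, and so does the left side. $\square$

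## 5. Generating series of arithmetic special cycles

**5.1. Proof of the Main Theorem.** Part (i) follows from Theorem B and 4.3. Part (ii) follows from (4.2) and 4.3.

For (iii), pull Theorem C back to $S$. We obtain forms $\sum_{m\ge0}a_i(m)q^m$ of weight $2g$ with rational coefficients, and classes $N_i$, such that $N(m)=\sum_ia_i(m)N_i$ for $m\ne0$. Choose arithmetic lifts $\widehat N_i$. For $m\ne0$ there is then a smooth form $\kappa(m,v)$ on $S(\mathbb C)$ with
$$\sum_ia_i(m)\widehat N_i=\widehat N(m,v)+a(\kappa(m,v)).$$
The current $\Xi(m,v)-\rho G_0(m,v)+\mu_D\wedge\kappa(m,v)$ is a Green current for $Z(m)$. It equals $\Xi(m,v)$ outside the support of $\rho$. By (4.2), its class is
$$\sum_ia_i(m)\,\widehat D\cdot\pi^*\widehat N_i+a\big((1-\rho)G_0(m,v)\big).$$
We take the same expression for $m=0$. The series is modular by 4.3. $\square$

**5.2. The product of two modular curves.** Let $g=r=1$ and let $P_m(j_1,j_2)$ be the equation of the Hecke correspondence $T(m)$, monic in $j_1$. Put $P_m=1$ for $m\le0$. Our sums contain both $x$ and $-x$, so $Z(m)=2T(m)$. Lemma 4.1 becomes an identity of functions,
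$$\Xi(m,v)=G(m,v)-2\log|P_m|^2.$$
It also holds for $m=0$ if we put
$$\Xi(0,v)=\sum_{x\ne0,\,Q(x)=0}s_x^*\xi+\tfrac1{12}\log|\Delta(z_1)\Delta(z_2)|^2+\log\frac{4\pi y_1y_2}{v}-\gamma ,$$
where $\gamma$ is Euler's constant. Indeed, the asymptotic formula of Theorem A for this function is Kronecker's limit formula.

Let $\sum e_m(v)q^m=-\frac1{24}+\frac1{8\pi v}+\sum_{m>0}\sigma_1(m)q^m$ be Hecke's Eisenstein series, and let $T(0)$ be $e_0(v)$ times the boundary of $X(1)^2$. Put
$$g_m=e_m(v)\log\big((1+|j_1|^2)(1+|j_2|^2)\big)-\log|P_m|^2.$$
The classes $(T(m),g_m)$ are $e_m(v)$ times a fixed class. By 4.3, the functions $\frac12\Xi(m,v)-g_m$ form a modular series.

Now let $\rho$ be any cut-off function equal to $1$ near the whole boundary. Then $\frac12(1-\rho)\Xi(m,v)+\rho g_m$ is a Green function for $T(m)$ on $X(1)^2$, and the resulting series is modular of weight $2$. This is the main theorem of [BK] in corrected form.

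**5.3. Remark.** There are two corrections. First, $\Xi(0,v)$ differs from twice the zero-term of [BK] by $-\log(4\pi v)-\gamma$.

Second, subtracting the boundary function of [BK] does not leave a smooth function. In their coordinates, take $m=-1$ and $z_2=iy_2$ with $y_2>1$, and average the modified function over $\operatorname{Re}z_1$. The terms with $d=0$ cancel the boundary function. The remaining terms are positive, and their sum has size $|q_1|^{vy_2/2+o(1)}$. The circle average of a smooth function cannot behave like this unless $vy_2/2$ is an even integer.

## Appendix. Rational equivalences for Jacobians

We realize maps from a curve to an elliptic curve as the zeros of a section of a vector bundle, by allowing base points. Such *quasimaps*, and the appearance of the mirror map when base points are removed, are familiar from Gromov–Witten theory; see [CK]. We twist by a Heisenberg group to exclude constant maps and singular targets.

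We work over $\mathbb Z[1/6]$ and adjoin the twelfth roots of unity, which is harmless with rational coefficients.

**A.1. Two pencils.** Let $(\ell,e,p)$ be $(3,3,3)$ or $(4,2,2)$, and put $c=e^\ell$. For $t=(t_0:t_1)$ let $E_t\subset\mathbb P^{\ell-1}$ be the curve $F_t=0$, where respectively
$$F_t=t_0(x_0^3+x_1^3+x_2^3)+t_1x_0x_1x_2,$$
$$F_t=\big(t_0(x_0^2+x_2^2)+t_1x_1x_3,\ \ t_0(x_1^2+x_3^2)+t_1x_0x_2\big).$$
The Heisenberg group $\mathsf H$, generated by $x_k\mapsto x_{k+1}$ and $x_k\mapsto\zeta_\ell^kx_k$, acts irreducibly on the coordinates. It acts on each $E_t$ through $K=(\mathbb Z/\ell)^2$. Classically, each $E_t$ is either a polygon of lines or a smooth curve of genus one on which $K$ acts freely.

Let $\mathcal B$ be the stack of connected $K$-torsors $\tilde C\to C$ over smooth curves of genus $g$, with a point $\tilde P\mapsto P$. Put $\mathsf G=\mathbb G_m\cdot\mathsf H$. A lift of $\tilde C$ to a $\mathsf G$-torsor gives bundles $\mathcal V$ and $\mathcal W$ on $C$, of ranks $\ell$ and $\ell-2$. It also gives maps $F_t:\mathcal V\to\mathcal W$, homogeneous of degree $e$. On $\tilde C$ these bundles are sums of copies of $\tilde L$ and $\tilde L^e$, for a line bundle $\tilde L$.

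Lifts exist étale locally on $\mathcal B$, and two lifts differ by a line bundle on $C$. Let $\mathcal P_d$, $d\in\frac1\ell\mathbb Z$, parametrize the lifts with $\deg\mathcal V=\ell d$, rigidified at $\tilde P$. Over each component of $\mathcal B$ it is empty or a torsor under the Jacobian.

For $d>2g-2$, the direct images $V_d$ of $\mathcal V$ and $W_d$ of $\mathcal W$ are vector bundles on $\mathcal P_d$. Their ranks satisfy
$$w_d:=\operatorname{rk}W_d=\ell d-(\ell-2)(g-1)=\operatorname{rk}V_d+2g-2 .$$
Let $\mathbb P(V_d)$ be the bundle of lines, with $\zeta=c_1(\mathcal O(1))$. On $\mathbb P(V_d)\times\mathbb P^1$, the expression $F_t(s)$ is a section of $W_d(e)\boxtimes\mathcal O(1)$. Let $\mathcal Q_d$ be its zero scheme and $[\mathcal Q_d]$ its localized Euler class. Let $R_d\in CH^{g-1}(\mathcal M_{g,1})$ be the push-forward of $\zeta\cap[\mathcal Q_d]$. We compute $R_d$ in two ways.

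**A.2. Lemma.** *On each class of $d$ modulo $\mathbb Z$, the class $c^{-d}R_d$ is a polynomial in $d$.*

**Proof.** Expanding the Euler class shows that $R_d$ is the push-forward from $\mathcal P_d$ of
$$\sum_{k=0}^{2g-1}(w_d-k)\,e^{w_d-k-1}\,c_k(W_d)\,s_{2g-1-k}(V_d),$$
where $s_k$ are the Segre classes. Twisting by $\mathcal O(iP)\otimes T_P^{-i}$ identifies $\mathcal P_d$ with $\mathcal P_{d+i}$. In $K$-theory,
$$V_{d+i}=\Big(V_d+\sum_{k=1}^i\mathcal V|_P\otimes T_P^k\Big)\otimes T_P^{-i},$$
and similarly for $W_{d+i}$. So the Chern characters are polynomial in $i$. $\square$

**A.3. The zero scheme.** A geometric point of $\mathcal Q_d$ is a section $s=\sigma s'$, where $\sigma$ defines a divisor of some degree $n$ and $s'$ vanishes nowhere. Then $s'$ is an equivariant map $\tilde C\to E_t$. Its image spans $\mathbb P^{\ell-1}$, since $\mathsf H$ acts irreducibly. As $\tilde C$ is irreducible, $E_t$ must be smooth, and the map has some degree $m>0$. It descends to $f:C\to E_t/K$, and $d=m/\ell+n$.

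In every characteristic, the curves with a map of degree $m$ to an elliptic curve form a locus of dimension at most $2g-2$. For separable maps to a fixed target, the tangent space has dimension $2g-2$. Varying the target adds one, and translations remove one. Inseparable maps factor through Frobenius. So $R_d$ is represented by a combination of horizontal components of these loci in $\mathcal M_{g,1}$, and we may compute the coefficients over $\mathbb C$.

Let $M_m$ be the stack of equivariant maps of degree $m$. It is smooth of dimension $2g$ by the transversality in 2.3. It is also proper over $\mathcal B$. Indeed, a limit exists in the proper zero scheme, so the limiting $E_t$ is smooth, and the map extends by Weil's extension theorem. Therefore $(\mathcal Q_d)_{\rm red}$ is the disjoint union of the smooth stacks $M_m\times_{\mathcal B}\operatorname{Sym}^nC$ with $m/\ell+n=d$. On each of them, $[\mathcal Q_d]$ is Poincaré dual to a class $\mathsf y\in H^{2n}$.

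Define $I_0$ and $I_1$ by
$$I_0(u)+\varepsilon I_1(u)=\sum_{n\ge0}u^n\,\frac{\prod_{k=1}^{en}(e\varepsilon+k)^{\ell-2}}{\prod_{k=1}^n(\varepsilon+k)^\ell}\pmod{\varepsilon^2}.$$
Write $\log I_0=\sum\alpha_ku^k/k!$ and $I_1/I_0=\sum\beta_ku^k/k!$.

Let $H\in H^2(E_t/K,\mathbb Q)$ be the class which pulls back to the hyperplane class. For $J\subset\{1,\dots,n\}$ let $\Delta_J\subset C^n$ be the corresponding diagonal. On it, let $\psi_J$ be the class of the tangent line at the common point, and $H_J$ the pull-back of $H$ by evaluation there.

**A.4. Lemma.** *The pull-back of $\mathsf y$ to $M_m\times_{\mathcal B}C^n$ is*
$$\sum_{\mathcal J}\ \prod_{J\in\mathcal J}\Delta_J\cdot\big(\alpha_{|J|}\psi_J+\beta_{|J|}H_J\big),\tag{A.1}$$
*where $\mathcal J$ runs over the partitions of $\{1,\dots,n\}$.*

**Proof. 1. A local model.** Let $\mathfrak A$ be the smooth Artin stack of the following data:

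- a finite scheme $\mathbf\Sigma$ with points $p_1,\dots,p_n$, locally isomorphic to the divisor $(e+1)\Sigma$ in $\mathbb A^1$, where $\Sigma=\sum p_i$;
- a $\mathsf G$-torsor on $\mathbf\Sigma$, and a parameter $t$ with $E_t$ smooth;
- a subbundle $\mathcal U\subset\mathcal V|_\Sigma$ of corank one;
- a section $s$ of $\mathcal V$ with $s|_\Sigma\in\mathcal U$.

Let $\mathfrak A_0$ be the locus $s|_\Sigma=0$. There $s=\sigma s'$, with $\sigma$ the equation of $\Sigma$. Let $\mathfrak J\subset\mathfrak A_0$ be the locus where $s'|_\Sigma$ spans a complement to $\mathcal U$ and $F_t(s')|_\Sigma=0$. It is smooth, since the cone over $E_t$ is smooth away from its vertex.

We claim that $\mathfrak J$ is open in the zero set of $F_t(s)\in H^0(\mathbf\Sigma,\mathcal W)$. Take a $\mathbb C[[\epsilon]]$-point of the zero set whose closed point lies in $\mathfrak J$. Near a point of $\Sigma$, trivialize the torsor and lift $s$ to a vector over $\mathbb C[[\epsilon,x]]$. A covector $\lambda$ defining $\mathcal U$ then satisfies $\lambda(s)=\sigma\cdot(\text{unit})$.

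Suppose that $s/\sigma$ has a pole at some $p_i$, which we move to $x=0$. For the Gauss norms of radius $\varrho<1$ we have $|s|_\varrho\ge|\sigma|_\varrho$. Equality holds for $\varrho$ near $1$ and fails for $\varrho$ near $0$. Choose $\varrho$ minimal such that equality holds on $[\varrho,1)$.

After rescaling $x$ to this radius, $s$ reduces to a rational map $\mathbb P^1\to\mathbb P^{\ell-1}$. This map is not constant, since otherwise equality would persist below $\varrho$. It lands in a smooth curve of genus one, because
$$|F_t(s)|_\varrho\le|\sigma|_\varrho^{e+1}<|s|_\varrho^e.$$
This is impossible. So $\sigma$ divides $s$, which proves the claim.

**2. The local class.** Along $\mathfrak J$, the localized Euler class of $F_t(s)$ is therefore $\mathsf y'\cap[\mathfrak J]$ with $\mathsf y'\in H^{2n}(\mathfrak J)$. The normal bundle of $\mathfrak A_0$ is $H^0(\Sigma,\mathcal U)$. On $\mathfrak A_0$ our section lies in the subbundle $H^0(\Sigma,\mathcal W(-e\Sigma))$, where it is transversal along $\mathfrak J$. The excess formula gives
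$$\mathsf y'\cdot c_{\rm top}\big(H^0(\Sigma,\mathcal U)\big)=c_{\rm top}\big(H^0(e\Sigma,\mathcal W)\big).\tag{A.2}$$

Stratify $\mathfrak J$ according to which $p_i$ coincide. Up to affine bundles and unipotent groups, the stratum of a partition is a fibre product of one copy of $(E_t/K)\times B\mathbb G_m$ for each block $J$. So its cohomology is a polynomial ring in the $\psi_J$ over the cohomology of this product of curves. Its normal Euler class $\prod\psi_J^{|J|-1}$ is not a zero divisor. By the Gysin sequences, as in the argument of Atiyah and Bott, a class on $\mathfrak J$ is determined by its restrictions to the strata.

On $\mathfrak J$ we have $\mathcal U\cong(\mathcal V/\mathcal O(\Sigma))|_\Sigma$. Filter both bundles in (A.2) by order of vanishing. On a stratum the Euler class on the left is not a zero divisor, and $\mathsf y'$ restricts to
$$\prod_J|J|!\,\psi_J^{|J|}\,\frac{\prod_{k=1}^{e|J|}(eH_J+k\psi_J)^{\ell-2}}{\prod_{k=1}^{|J|}(H_J+k\psi_J)^\ell}.$$
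A diagonal of $k$ points inside the block $J$ restricts to $\psi_J^{k-1}$, and $H_J^2=0$. By the exponential formula, (A.1) has the same restrictions. So $\mathsf y'$ is given by (A.1).

**3. Comparison.** Give all zero loci their derived structure. Let $\mathcal Q'$ parametrize a point of our component of $\mathcal Q_d$, points $p_1,\dots,p_n\in C$, and a subbundle $\mathcal U$ with $s|_\Sigma\in\mathcal U$. Restriction to $(e+1)\Sigma$ maps $\mathcal Q'$ to the zero locus in $\mathfrak A$. We keep the open part lying over $\mathfrak J$.

This map is quasi-smooth. Indeed, the only possible higher obstruction lies in
$$\mathbb H^2\big(C,[\mathcal V\xrightarrow{dF_t}\mathcal W](-(e+1)\Sigma)\big),$$
which vanishes because $dF_t$ is generically surjective.

The fibre product with $\mathfrak J$ has virtual dimension $2g+\ell n$. Classically it is an affine bundle over $M_m\times_{\mathcal B}C^n$, given by the choice of $\mathcal U$. This is smooth of the same dimension. By functoriality and base change of virtual classes [Kh], the virtual class of $\mathcal Q'$ is the pull-back of $\mathsf y'$, capped with the class of this affine bundle.

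On the other hand, $\mathcal Q'\to\mathcal Q_d$ is flat. With unordered points it is even smooth, since moving $\Sigma$ changes $s|_\Sigma\bmod\mathcal U$ by an isomorphism. So the virtual class of $\mathcal Q'$ is also the pull-back of $[\mathcal Q_d]$. This proves the lemma. $\square$

Let $V_p$ be the operator $q\mapsto q^p$, and put $\mathsf P_p=(1-V_p)(1-pV_p)$. Fix a linear form $\Lambda_0$ on $CH^{g-1}(\mathcal M_{g,\mathbb Z[1/6]})_{\mathbb Q}$, and put $\phi=\sum_{m\ge1}\Lambda_0(N(m))q^m$.

**A.5. Proposition.** *The series $\mathsf P_p\phi$ is a meromorphic modular form of weight $2g$ for $\Gamma_0(\ell^2)$. For $p=2$ it has no poles in $\mathbb H$.*

**Proof.** The maps $f$ that occur in A.3 are those which are surjective on $H_1$ modulo $p$. Apply Möbius inversion to the subgroups of $\mathbb F_p^2$. It shows that these maps contribute to $N(m)$ the cycle
$$N_p(m)=N(m)-(p+1)N(m/p)+pN(m/p^2).$$

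Fix $C$, $P$, $t$ and the homomorphism of Jacobians induced by $f$. The corresponding fibre of $M_m\times_{\mathcal B} C^n$ is $E_t\times C^n$. On it, $\zeta$ is the hyperplane class of $E_t$ plus $\sum_i[p_i=P]$. We have $\int_C\psi=2-2g$ and $\int_Cf^*H=m/\ell$. So A.4 gives
$$\sum_n\frac{u^{m/\ell+n}}{n!}\int_{E_t\times C^n}\mathsf y\,\zeta=\ell\Big(1+u\frac d{du}\frac{I_1}{I_0}\Big)I_0^{2-2g}\,q^m,\qquad q=\big(u\,\exp(I_1/I_0)\big)^{1/\ell}.$$
The Wronskian of the hypergeometric equation shows that the bracket equals $1/((1-cu)I_0^2)$.

Multiply $R_d$ by the cotangent class at $P$ and push it to $\mathcal M_g$. We obtain the coefficient of $u^d$ in
$$\frac{\sum_mN_p(m)\,q^m}{(1-cu)\,I_0^{2g}},$$
up to a non-zero factor independent of $d$. By A.2, $\mathsf P_p\phi/I_0^{2g}$ is therefore a polynomial in $u^{1/\ell}$ and $(1-cu)^{-1}$.

It remains to insert the inversion formulas of Ramanujan and Jacobi (see [BBG]). Put $\mathsf a(q)=\sum q^{m^2+mn+n^2}$ and $\vartheta(q)=\sum q^{n^2}$. Then
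$$\ell=3:\quad I_0=\mathsf a(q^3),\quad 6u^{1/3}=\frac{\mathsf a(q)}{\mathsf a(q^3)}-1;$$
$$\ell=4:\quad I_0=\vartheta(q^4)^2,\quad 2u^{1/4}=\frac{\vartheta(q)}{\vartheta(q^4)}-1 .$$
For $\ell=4$, the function $\vartheta$ has no zeros, and $16u$ is Legendre's modular function, which omits the value $1$. $\square$

**Proof of Theorem C.** We descend to level one by an argument in the style of Ihara's lemma. Put $\phi_p=\mathsf P_p\phi$. The series $\phi=\sum_{k\ge0}(2^{k+1}-1)V_2^k\phi_2$ converges on $\mathbb H$. So $\phi_3$ has no poles in $\mathbb H$ either.

Let $\mathsf M$ be the smooth representation of $\mathrm{PGL}_2(\mathbb A_f)$ on weakly holomorphic forms of weight $2g$. On it, $V_p$ is $p^{-g}$ times a diagonal element $a_p\in\mathrm{PGL}_2(\mathbb Q_p)$. Let $\mathsf M'$ be the subspace of forms unramified outside $2$.

Since $\mathsf P_2\phi_3=\mathsf P_3\phi_2$, the image $\bar\phi_3$ of $\phi_3$ in $\mathsf M/\mathsf P_3\mathsf M'$ is killed by $\mathsf P_2$. So $\bar\phi_3$ and $a_2\bar\phi_3$ span a space stable under $a_2$. Its pointwise stabilizer in $\mathrm{PGL}_2(\mathbb Q_2)$ is open and normalized by $a_2$. Hence it contains the upper and lower unipotent subgroups, and therefore $a_2^2$.

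Thus $V_2^2=4^{-g}$ on this space. As $g\ge2$, the operator $\mathsf P_2$ is invertible there. So $\bar\phi_3=0$, that is, $\phi_3=\mathsf P_3F$ with $F\in\mathsf M'$. After averaging over $\mathrm{PGL}_2(\mathbb Z_2)$ we may assume that $F$ has level one. A Laurent series killed by $\mathsf P_3$ is constant, so $F-\phi$ is constant. In particular $F\in M_{2g}(\mathrm{SL}_2(\mathbb Z))$.

This holds for every $\Lambda_0$. So the classes $N(m)$ satisfy all linear relations among the non-constant coefficients of the forms in $M_{2g}(\mathrm{SL}_2(\mathbb Z))$. Since this space has finite dimension, the theorem follows. $\square$
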